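\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sz}[1]{\langle #1\rangle}

\begin{document}

\title[SDEs with Critical Random Drift]{On the Continuum Limit of SDEs with Critical Random Drift and Driven by Stable Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

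\begin{abstract}
Let $d\ge2$ and $1<\alpha<2$. We consider the equation
\[
dX_t=dS_t+\la\, b(s+t,X_t)\,dt,\qquad X_0=x,
\]
where $S$ is a rotationally symmetric $\alpha$-stable process and $b$ is an isotropic Gaussian distribution that is invariant in law under the scaling of $S$. We mollify $b$ at scale $\ep$ and show that the sign of an explicit constant $\beta$ decides what happens as $\ep\to0$. If $\beta>0$, then for all small $\la$ the drift disappears in the limit. If $\beta<0$, then the equation is asymptotically free: in the window $\la^{-2}=2|\beta|\log\frac1\ep+\beta'\log\log\frac1\ep+\theta+o(1)$, the solutions converge to a limit that still depends on $b$. The limits form a one-parameter family which does not depend on the mollifier, and a change of scale translates the parameter.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the stochastic differential equation
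\begin{equation}\label{sde}
\begin{cases}dX_t=dS_t+\la\, b(s+t,X_t)\,dt,& t\ge0,\\ \ X_0=x,\end{cases}
\end{equation}
where $S$ is a $d$-dimensional $\alpha$-stable process, $1<\alpha<2$, and $\la\ge0$ is a coupling constant. For $z=(t,x)$ and $r>0$ put
\[
r\circ z:=(r^\alpha t,rx),\qquad \gamma:=\alpha-1,\qquad \Theta_rb(z):=r^{\gamma}b(r\circ z).
\]
The rescaled process $r^{-1}X_{r^\alpha t}$ solves an equation of the same form with drift $\Theta_rb$. Jin \cite{Jin} proved that (\ref{sde}) has a unique weak solution if $S$ is non-degenerate and $b\in L^q(L^p)$ with $d/p+\alpha/q<\alpha-1$. This inequality says exactly that $\Theta_rb\to0$ in $L^q(L^p)$ as $r\to0$, and the proof expands the time-space resolvent of $X$ around that of $S$. For time-independent Kato-class drifts, see \cite{CW}.

Later work has allowed $b$ to be a distribution. The scaling threshold is then the H\"older regularity $1-\alpha$. Regularity above $(1-\alpha)/2$ was treated in \cite{ABM,CM}, and Kremp and Perkowski \cite{KP} reached $(2-2\alpha)/3$ for enhanced drifts. Function-valued drifts with critical singularities are studied in \cite{KY}. For random distributions on the threshold itself, we know of no rigorous result when $\alpha<2$. A non-rigorous renormalization group analysis of static random forces was given by Fogedby \cite{Fo}.

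More is known for Brownian noise, under structural assumptions on the drift. Critical and supercritical divergence-free drifts are treated in \cite{GP,CHZ}. For critically correlated incompressible random drifts the diffusivity diverges logarithmically, and the scaling limits are Brownian \cite{CHT,YY,ABK1}. For the gradient of a log-correlated field, where the process is reversible, a non-Gaussian limit was constructed in \cite{ABK2}. Critical stochastic PDEs are studied in \cite{CSZ,DS,Phi}, among other works.

We study (\ref{sde}) on the threshold, for a drift that is neither divergence-free nor a gradient. The process $S$ is rotationally symmetric; its normalization is fixed in Section 2. Let $w$ be a smooth, centered, stationary Gaussian vector field on $\BR^{1+d}$ whose covariance $\Sigma$ is isotropic and has compact support (see Assumption \ref{ass}). The drift $b$ is the centered Gaussian distribution with covariance
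\begin{equation}\label{cov}
\int_0^\infty r^{-2\gamma}\,\Sigma(r^{-1}\circ z)\,\frac{dr}r .
\end{equation}
Thus $\Theta_rb$ has the law of $b$ for every $r$. Define
\begin{equation}\label{beta}
\beta:=\frac1d\int_0^\infty t\,\BE\bfE\big[\operatorname{div}w(0,0)\,\operatorname{div}w(t,S_t)\big]\,dt,
\end{equation}
where $S$ is independent of $w$. Both signs of $\beta$ occur (Remark \ref{signs}).

A \emph{mollifier} is a smooth probability density $\varrho$, supported in the unit ball of $\BR^{1+d}$ and radial in $x$. Let $\varrho_\ep(z):=\ep^{-d-\alpha}\varrho(\ep^{-1}\circ z)$ and $b_\ep:=\varrho_\ep*b$. For $z=(s,x)$, let $\bfP^{\ep,\la}_z$ be the law on the Skorokhod space of the solution to (\ref{sde}) with $b_\ep$ in place of $b$. It is a random probability measure, being a function of $b$. Let $\bfP^\infty_z$ be the law of $x+S$. For a family $\bfP$ of such random laws, let $(\CZ_r\bfP)_z(\Theta_rb)$ be the law of $(r^{-1}X_{r^\alpha t})_{t\ge0}$ under $\bfP_{r\circ z}(b)$. Then
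\begin{equation}\label{zoom}
\CZ_r\bfP^{\ep,\la}=\bfP^{\ep/r,\la}.
\end{equation}
Convergence of random laws means convergence in probability for the weak topology. Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge2$ and $1<\alpha<2$. Suppose that Assumption \ref{ass} holds and that $\beta<0$. There are a constant $\beta'\in\BR$ and random laws $\bfP^\theta_z$, $\theta\in\BR$, which are measurable functions of $b$ and do not depend on the mollifier, with the following properties.\\
(i) For every mollifier $\varrho$ there is a constant $\theta_\varrho$ such that, if $\la_\ep>0$,
\begin{equation}\label{window}
\la_\ep^{-2}=2|\beta|\log\tfrac1\ep+\beta'\log\log\tfrac1\ep+\theta_\varrho+\theta_\ep,\qquad \theta_\ep\to\theta\in(-\infty,\infty],
\end{equation}
then $\bfP_z^{\ep,\la_\ep}\to\bfP^\theta_z$ as $\ep\to0$, for every starting point $z$.\\
(ii) For $\theta\in\BR$, the law $\bfP^\theta_z$ is not almost surely constant as a function of $b$. In particular, it differs from $\bfP^\infty_z$. Under $\bfP^\theta_z$, the path is the sum of a copy of $S$ and a continuous process.\\
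(iii) We have $\CZ_r\bfP^\theta=\bfP^{\theta+2|\beta|\log(1/r)}$ for all $r>0$, and $\bfP_z^\theta\to\bfP_z^\infty$ as $\theta\to\infty$. The families $\bfP^\theta$ are pairwise distinct.
\end{theorem}

So the coupling tends to zero, and yet the limit feels the drift. By (iii), the limit is unique up to a choice of the unit of length, and on small scales it looks like $S$. In the language of field theory, these are dimensional transmutation and asymptotic freedom. The statement has the same shape as the construction of the critical two-dimensional stochastic heat flow \cite{CSZ}, with the difference that our limit is a function of the given field. For the other sign of $\beta$ the conclusion is the opposite one.

\begin{theorem}\label{trivial}
Let $d\ge2$ and $1<\alpha<2$. Suppose that Assumption \ref{ass} holds and that $\beta>0$. For every mollifier there is $\la_0>0$ such that $\bfP_z^{\ep,\la_\ep}\to\bfP_z^\infty$ for every $z$ and every choice of $\la_\ep\in[0,\la_0]$.
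\end{theorem}

We do not treat $\beta=0$, large fixed couplings, or $\theta_\ep\to-\infty$. Nor do we characterize $\bfP^\theta$ by a martingale problem.

Let us describe the proof. As in \cite{Jin}, the basic object is a time-space resolvent, but we expand it one scale at a time. A large jump of $S$ is a sum of independent Gaussian parts. If we observe the process in the middle of its large jumps, we obtain a Markov chain whose transition density $T$ is bounded, whatever the drift is. A change of scale acts on $T$ by an exact formula. We show that this action contracts all directions but one, and that it does so for the \emph{difference} of two solutions, even in regions where the field is large. The remaining direction is an effective coupling, which we follow to fifth order.

Multiscale arguments for non-reversible motion in random media go back to \cite{BK,SZ}. Finite-range decompositions, large-field regulators and the separation of a marginal coupling are tools of constructive field theory; see \cite{GK,Br}. The sprinkling step in Lemma \ref{conf} is of the kind used in \cite{Sz}. No theorem from these works is used.

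Section 2 introduces the kernels and the norms. Section 3 contains the estimates for one change of scale. In Section 4 we determine the flow of the effective coupling. The two theorems are proved in Section 5.

\section{Preliminaries}

We write $B(z,R)$ for the closed Euclidean ball in $\BR^{1+d}$, $B_R:=B(0,R)$ and $\tau_zf:=f(z+\cdot)$. The symbols $\BE$ and $\|\cdot\|_{L^p}$ refer to the random field.

\begin{assumption}\label{ass}
The covariance $\Sigma$ is smooth and supported in $B_1$. It satisfies $\Sigma(t,Ox)=O\Sigma(t,x)O^T$ for all $O\in O(d)$, and $\int\Sigma(z)dz$ is positive definite.
\end{assumption}

\begin{remark}\label{signs}
Let $\Sigma(t,x)=\Sigma_0(t/s)\Sigma_1(x)\mathrm{Id}$. As $s\to0$,
\[
s^{-2}\beta\to d^{-1}|\Delta\Sigma_1(0)|\int_0^\infty t\,\Sigma_0(t)\,dt .
\]
The limit is positive if $\Sigma_0\ge0$. Now let $\chi\ge0$ be a positive definite bump function and $\Sigma_0(t)=\chi(t)(\eta+\cos\omega t)$. Since $\int_0^\infty t\chi(t)\cos(\omega t)dt\sim-\chi(0)\omega^{-2}$, the limit is negative when $\omega$ is large and then $\eta>0$ is small. Thus oscillating compressible fields give $\beta<0$.
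\end{remark}

We fix two mollifiers, in order to compare them. Constants $C,c>0$ may depend on $d,\alpha,\Sigma$ and these mollifiers. A \emph{model} $(\ep,\la)$ consists of one of the two mollifiers, a cutoff $\ep\in(0,1]$ and a coupling $\la\in[0,1]$. Models with $\la=0$ are called free.

\subsection*{The noise}
Let $\Gamma_u$ be convolution in $x$ with the Gaussian law $N(0,u^2\mathrm{Id})$, and $\Gamma:=\Gamma_1$. We realize $S$ by a Poisson process of times and \emph{marks} $(t,u)$ with intensity $\alpha u^{-1-\alpha}dt\,du$. A mark $u$ produces a jump with law $N(0,3u^2\mathrm{Id})$. The exponent $\psi(k)$ of $S$ is then a multiple of $|k|^\alpha$, and marks above $r$ arrive at rate $r^{-\alpha}$. Let
\[
W_r:=r^{-\alpha}+\alpha\int_0^r(1-\Gamma_u^3)u^{-1-\alpha}du,\qquad W:=W_1 .
\]
The symbol of $W$ satisfies $\max(1,\psi)\le W\le1+\psi$.

Given a model, let $Z$ be the time-space process with drift $\la b_\ep$ that uses only the jumps with marks at most $1$. Let $\fe$ be the time of the first mark above $1$; it is a standard exponential variable. The probability that $Z$ has a jump longer than $R\ge1$ before $\fe$ is at most $Ce^{-R}$. The law of $Z_\fe$ is the resolvent $V=(W-\partial_t-\la b_\ep\cdot\nabla)^{-1}$. We put
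\[
T^{\ep,\la}:=\Gamma V\Gamma,\qquad \delta^{\ep,\la}:=T^{\ep,\la}-T^0,
\]
where the superscript $0$ refers to the free model. The Markov kernel $T^{\ep,\la}$ has a density bounded by $1$, and its mass on the slice at time $t'>t$ is $e^{-(t'-t)}$.

\subsection*{The field}
Let $b_I$ be the field obtained by restricting the integral (\ref{cov}) to an interval $I$. These fields are taken independent for disjoint intervals. Put $\xi:=b_{(0,1]}$. We use three facts.

First, the restrictions of $b_{(0,\ell]}$ to two sets are independent if the difference of the sets does not meet $\ell\circ B_1$.

Second, if $I\subset(\ell,\infty)$ and $\ell\ge1$, then $b_I$ is smooth. Its standard deviation is at most $C\ell^{-\gamma}$, and that of each derivative is at most $C\ell^{-1-\gamma}$. Their suprema over unit balls have Gaussian tails on the same scales.

Third, the spectral density of $\xi$ is at least $c(1+|\cdot|)^{\alpha-d-2}\mathrm{Id}$, by Assumption \ref{ass}. So the Cameron--Martin space of $\xi$ contains the Sobolev space $H^d$. For smooth $\phi$ put $\sz{\phi}(z):=\max_{|k|\le d}|\partial^k\phi(z)|$ and $\sz{\phi}_R:=\sup_{B_R}\sz\phi$. Cutting off $\phi$ outside $B_R$, $R\ge1$, we obtain a centered Gaussian variable $I_R(\phi)$, linear in $\phi$ and measurable with respect to $\xi$, such that
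\begin{equation}\label{CM}
\|I_R(\phi)\|_{L^2}\le CR^C\sz\phi_{2R},\qquad \BE f(\xi+\phi)=\BE\big[f(\xi)e^{I_R(\phi)-\frac12\BE I_R(\phi)^2}\big]
\end{equation}
for every $f$ that depends only on the field in $B_R$.

The size of a smooth background $\phi$ is measured by
\[
G(\phi):=\sup_z\frac{e^{\sz\phi(z)}}{1+|z|}\ge1 .
\]
Clearly $G(\tau_z\phi)\le(1+|z|)G(\phi)$. The moments of $G(b_I)$ are bounded uniformly in $I\subset(1,\infty)$. Let $\phi=b_{(1,L]}+\Theta_{1/L}\phi'$. Then $\Theta_L(\xi+\phi)$ has the law of $\xi+\phi'$. Since $\sz{\Theta_{1/L}\phi'}(y)\le L^{-\gamma}\log((1+|y|)G(\phi'))$, we have for $L^{-\gamma}\le1/2$ and $q<\infty$
\begin{equation}\label{reg}
\|G(\tau_z\phi)\|_{L^q}\le C_q\big((1+|z|)G(\phi')\big)^{L^{-\gamma}} .
\end{equation}
Thus a fixed power of $G$ on one scale costs only a small power of $G$ on the next scale.

We also use two standard inequalities \cite{Ro}. If $p\ge2$ and the $X_i$ are independent, then
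\begin{align}
\textstyle\|\sum X_i\|_{L^p}&\le C\textstyle\big(\sum\|X_i\|_{L^p}^2\big)^{1/2}&&\text{for centered }X_i,\label{MZ}\\
\textstyle\|\sum X_i\|_{L^p}&\le C\textstyle\sum\BE X_i+C\big(\sum\|X_i\|_{L^p}^p\big)^{1/p}&&\text{for }X_i\ge0.\label{Ros}
\end{align}
They extend to finitely dependent families by splitting the sum.

\subsection*{The norms}
A \emph{kernel} is a Borel function $F(z,z';b)$ that is covariant under translations and vanishes unless $t'>t$. It is \emph{$R$-local} if $F(0,\cdot\,;b)$ is supported in $B_R$ and depends only on $b$ in $B_R$. The only $0$-local kernel is $0$. A kernel is \emph{balanced} if it is covariant under $O(d)$ and has integral zero on each time slice. The kernels $\delta^{\ep,\la}$ are balanced.

Let $a\in(0,1/3)$ be the exponent given by Lemma \ref{conf} below. Put $p_0:=2d/(d-\alpha)$; exponents $p$ will lie in $[p_0,6^{10}p_0]$. Define
\begin{gather*}
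[F]_{p,m}:=\sup_{\phi:\,G(\phi)<\infty}G(\phi)^{-m}\sup_z\|F(0,z;\xi+\phi)\|_{L^p},\\
\|F\|_p:=\sup_{R\ge0}e^{R^a}\inf_{F'}[F-F']_{p,1},\qquad
\|F\|'_p:=\sup_{R\ge0}e^{R^a/20}\inf_{F'}[F-F']_{p,6},
\end{gather*}
where the infima are over $R$-local kernels. Note that $\|F\|_p'\le\|F\|_p$. We write $F^R$ for an $R$-local kernel that attains the infimum up to a factor $2$. Since $R$-local kernels vanish for $|z|>R$,
\begin{equation}\label{decay}
\|(F-F^R)(0,z;\xi+\phi)\|_{L^p}\le2\|F\|'_p\,G(\phi)^6e^{-\max(R,|z|)^a/20}.
\end{equation}
The analogous bound holds for $\|F\|_p$.

\section{Estimates for One Change of Scale}

In this section $L$ is large, and the constants do not depend on $L$. Put
\[
\Gamma':=\Gamma_{\sqrt{L^2-1}},\qquad j:=\alpha\int_1^L\Gamma_{\sqrt{3u^2-2}}\,u^{-1-\alpha}du ,
\]
so that $W_L=W-\Gamma j\Gamma$. In other words, a jump with mark in $(1,L]$ is the sum of three independent parts, of which the first and the last are standard Gaussian. Let $Y_n$ be the position after the first two parts of the $n$-th such jump. Until the first mark above $L$, the sequence $(Y_n)$ is a Markov chain with kernel $Tj$, where $T=T^{\ep,\la}$. Summing over the number of jumps, we find
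\[
\Gamma V_L\Gamma=(1-Tj)^{-1}T,\qquad V_L:=(W_L-\partial_t-\la b_\ep\cdot\nabla)^{-1}.
\]
Define
\begin{gather*}
H:=\Gamma'(1-Tj)^{-1}=\Gamma'+\Gamma_LV_L\Gamma j,\qquad K:=(1-jT)^{-1}\Gamma'=\Gamma'+j\Gamma V_L\Gamma_L,\\ M:=j(1-Tj)^{-1}.
\end{gather*}
Let $\nu$ be Lebesgue measure on $[0,\infty)$ plus a unit mass at $0$. These three kernels have densities with respect to $\nu$ in the time increment and Lebesgue measure in space. The densities satisfy
\begin{equation}\label{dens}
H\le1,\qquad M\le1,\qquad K\le CL^{-d},\qquad H^0=K^0\le CL^{-d}.
\end{equation}

Consider a second model, whose objects carry a tilde. For a kernel $F$ define
\begin{equation}\label{defL}
\CL F(0,z';\Theta_Lb):=L^d\int H(0,z)F(z,z'')\tilde K(z'',L\circ z')\,\nu(dt)\nu(ds)\,dx\,dx'',
\end{equation}
where $z=(t,x)$ and $z''=(L^\alpha t'-s,x'')$. The operator $\CL$ maps balanced kernels to balanced kernels. We denote it by $\CD$ when both models are free. By scaling, $T^{\ep/L,\la}$ is $L^{-\alpha}\Gamma_LV_L\Gamma_L$ written in the \emph{new units} $L^{-1}\circ z$. The resolvent identity therefore gives the exact formula
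\begin{equation}\label{exact}
T^{\ep/L,\la}-T^{\tilde\ep/L,\tilde\la}=\CL\big(T^{\ep,\la}-T^{\tilde\ep,\tilde\la}\big).
\end{equation}

We begin with a bound on the range of the process. Let
\[
U(R;z):=\sup_{y\in B(z,R)}\bfP_y\big(Z\text{ leaves }B(z,3R)\text{ before }\fe\big).
\]
It depends only on the field in $B(z,3R+1)$. Let $\bar u(R,h)$ be the supremum of $\BE\,U(R;0)(b_{(0,\ell]}+\phi)$ over $1\le\ell\le\sqrt R$ and $\sz\phi_{4R}\le h$. We shall fix a small $\eta_0$ and then a large $R_0$, and consider the condition
\begin{equation}\label{C}
\bar u(R_0,3)\le\eta_0 .
\end{equation}
A model $(\ep,\la)$ is \emph{confined} if $(\ep',\la)$ satisfies (\ref{C}) for all $\ep'\in[\ep,1]$. We take $R_0$ so large that the exit probability in $U(R_0;0)$ is at most $\eta_0/2$ whenever the drift is bounded by $1$ on $B_{3R_0}$. In particular, free models are confined.

\begin{lemma}\label{conf}
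There is $a\in(0,1/3)$ such that every confined model satisfies
\[
\BE\,U(R;z)(\xi+\phi)\le CG(\tau_z\phi)e^{-R^{3a}},\qquad R\ge1 .
\]
The same bound holds for every model, with $C$ depending on a lower bound for $\ep$.
\end{lemma}

\begin{proof}
``\textit{Step 1}'': Consider a path that starts in $B_{20R}$, leaves $B_{60R}$, and has no jump longer than $R$. It first leaves a ball $B(y,3R)$ from $B(y,R)$, with $|y|\le20R$. Later it does the same with a center $y'$ such that $40R\le|y'|\le41R$. The centers can be taken in fixed sets of bounded cardinality. By the strong Markov property,
\[
U(20R;0)\le\sum_yU(R;y)\sum_{y'}U(R;y')+Ce^{-R}.
\]
Given the part of the field on scales above $\sqrt R$, the two sums are independent. That part has $\sz\cdot_{80R}\le R^{-\gamma/4}$ outside an event of probability $Ce^{-R^{\gamma/3}}$. Hence
\[
\bar u(20R,h-R^{-\gamma/4})\le C\bar u(R,h)^2+Ce^{-R^{\gamma/3}} .
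\]
Let $q:=\min(3/2,20^{\gamma/3})$. For small $\eta_0$ and large $R_0$, (\ref{C}) and induction give $\bar u(20^kR_0,2)\le\eta_0^{q^k}$. We absorb the scales above $\sqrt R$ into the background once more, and treat general $R$ by covering. This gives $a_0>0$ such that (\ref{C}) implies
\begin{equation}\label{conf1}
\BE\,U(R;0)(b_{(0,\ell]}+\phi)\le Ce^{-R^{a_0}}\qquad\text{for all }\ell\ge1,\ \sz\phi_{4R}\le1 .
\end{equation}

``\textit{Step 2}'': Take $z=0$, $R$ large and $a_1:=\gamma/36$. If $\sz\phi_{4R}>R^{a_1}$, then $G(\phi)\ge e^{R^{a_1}}/(1+4R)$, and the assertion is trivial for $3a<a_1$. Otherwise put $r:=R^{-a_1/\gamma}$, so that $\sz{\Theta_r\phi}\le1$ on $r^{-1}\circ B_{4R}$.

Suppose that $\ep\le r$. Cut the path at the jumps with marks above $r$. Outside an event of probability $Ce^{-R^{1/6}}$, there are at most $R^{1/3}$ pieces and no jump is longer than $R^{1/3}$. After rescaling, each piece is governed by the model $(\ep/r,\la)$ in a field with the law of $b_{(0,1/r]}+\Theta_r\phi$. Cover $r^{-1}\circ B_{3R}$ by $R^C$ balls of radius $R^{1/3}$ and apply (\ref{conf1}). Except with averaged probability $CR^Ce^{-R^{a_0/3}}$, each piece that starts in $B_{3R}$ moves by at most $4R^{1/3}$. The total displacement is then at most $5R^{2/3}<2R$.

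Suppose that $\ep>r$. Then $\varrho_\ep*\xi$ and its first derivatives have standard deviation at most $Cr^{-3}=CR^{1/12}$. So the drift is at most $2R^{1/3}$ on $B_{3R}$, outside an event of probability $Ce^{-R^{1/3}}$. The assertion follows because $\fe$ and the supremum of the noise up to $\fe$ have exponential moments. This case does not use (\ref{C}), which proves the last statement.
\end{proof}

\begin{lemma}\label{prop}
For large $L$ there is $\eta_L>0$ with the following property. If $(\ep,\la)$ is confined and $\|\delta^{\ep,\la}\|_{p_0}\le\eta_L$, then $(\ep/L,\la)$ satisfies (\ref{C}).
\end{lemma}

\begin{proof}
We cut off the background in (\ref{C}) outside $B_{3R_0+1}$ and return to the old units. The field is then $\xi+\phi$, where the moments of $G(\tau_z\phi)$ are bounded uniformly in $z$ and $L$. Start in $L\circ B_{R_0}$ and put $\mathcal B:=L\circ B_{4R_0}$. Let $N$ be the number of marks in $(1,L]$ before the first mark above $L$. We exclude four events, with bounds that are uniform in the starting point.

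(i) The elapsed time exceeds $R_0L^\alpha$, or $N>L^2$, or one of the $2N$ standard Gaussian parts exceeds $L$. This has probability $e^{-R_0}+o(1)$ as $L\to\infty$.

(ii) One of the first $L^2+1$ pieces starts in $\mathcal B$ and moves by more than $4L$. This has probability at most $(L^2+1)\sum_yU(L;y)$, where $y$ runs over an $L$-net of $\mathcal B$. By Lemma \ref{conf}, the mean of this bound is $o(1)$.

(iii) Couple $(Y_n)$ maximally, step by step, with the free chain that has the same $Y_1$. We exclude the event that the coupling fails at a step from $\mathcal B$. The occupation density of the free chain is at most $1$. So the probability is at most $\int_{\mathcal B}\int|\delta(z,z')|dz'dz$, whose mean is at most $CL^C\eta_L$.

(iv) The free chain moves in space by more than $R_0L/2$ from the end of the first piece. Its steps are centered with variance at most $CL^{2-\alpha}$, and $N$ has mean at most $L^\alpha$. By Doob's inequality, the probability is at most $C/R_0^2$, with $C$ depending only on $d$ and $\alpha$.

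Outside these events the spatial displacement is at most $R_0L/2+9L\le R_0L$, so the path stays in $L\circ B_{3R_0}$. It remains to choose $R_0$, then $L$, then $\eta_L$.
\end{proof}

Next we record the perturbation expansion for a fixed cutoff. Let
\[
T^k_\ep:=\Gamma V^0(b_\ep\cdot\nabla V^0)^k\Gamma .
\]

\begin{lemma}\label{init}
We have $\CD T^1_\ep=T^1_{\ep/L}$, and $\|T^1_\ep\|_p\le C_0$ for all $\ep\in(0,1]$. Moreover, for $k\le5$,
\[
\|T^k_\ep\|_p\le C,\qquad \Big\|\delta^{\ep,\la}-\sum_{k=1}^5\la^kT^k_\ep\Big\|_p\le C\la^6 ,
\]
where $C$ depends on a lower bound for $\ep$.
\end{lemma}

\begin{proof}
The first identity follows from $H^0\Gamma V^0=\Gamma_LV_L^0$. The variable $T^1_\ep(0,z')$ is the integral of $b_\ep$ against a function bounded by $Ce^{-c|z|-c|z'|}$. The covariance of $\xi$ is integrable, and $|\phi(z)|\le\log((1+|z|)G(\phi))$. Restricting the test function to a ball therefore gives the bound $C_0$.

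By It\^o's formula, $V=V^0+\la Vb_\ep\cdot\nabla V^0$. Hence the remainder is $\la^6\Gamma Vf$ with $f:=(b_\ep\cdot\nabla V^0)^6\Gamma$. Move the gradients to the right. Then $f$ is a finite sum of integrals of products of six derivatives of $b_\ep$. The integrals are against convolution kernels with exponential moments, the last of which is a function bounded by $Ce^{-c|z|}$. In the field $\xi+\phi$, the supremum of each derivative over $B_R$ has $L^q$ norm at most $C_q\log((2+R)G(\phi))$. For large $R$, restrict each convolution kernel and the path of $Z$ to distance $R/10$. The result is $R$-local. By Lemma \ref{conf} and H\"older's inequality, applied on dyadic annuli, the error is at most $CG(\phi)e^{-R^{2a}}$ in $L^p$. The kernels $T^k_\ep$ are treated in the same way.
\end{proof}

In the next two statements we assume that $(\ep/L,\la)$ and $(\tilde\ep/L,\tilde\la)$ are confined. The first one shows that $\CL$ restores locality. It is important that the exponent $p$ is the same on both sides.

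\begin{lemma}\label{tail}
Let $F$ be $R$-local with $R\ge1$ and $[F]_{p,6}\le1$. Let $R'\ge200(1+R/L)$. There is an $R'$-local kernel $F'$ such that
\[
[F']_{p,1}\le C(LRR')^C,\qquad [\CL F-F']_{p,1}\le C(LR)^Ce^{-R'^{2a}} .
\]
The second bound also holds for the part of (\ref{defL}) with $z\notin L\circ B_{R'/4}$.
\end{lemma}

\begin{proof}
We use the new units, in which the field is $\xi+\phi'$. By (\ref{reg}), the $L^p$ norm of $F(z,z'')$ is at most $C((1+|z|)G(\phi'))^{1/2}$. Each of $H$ and $\tilde K$ is an average over one path $Z$ of the rescaled model, with a Gaussian displacement at both ends. These displacements have variance between $L^{-2}$ and $3$. (The atom at time zero is a single Gaussian displacement.) Define $F'$ by keeping only $|z|<R'/4$, $|z'|\le R'$ and paths contained in $B_{R'/2}$. The first bound follows from (\ref{dens}).

Put $q:=\max(|z|,R')/100$. A discarded contribution contains a Gaussian displacement longer than $q$, or a path that visits both $B(z,6q)$ and the complement of $B(z,15q)$. If such a path has no jump longer than $q$, it visits the shell $10q\le|y-z|\le11q$ between these two visits. Hence the discarded part of $H(0,z)\tilde K(z'',z')$ is at most $CL^C\bar U(z)$, where
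\[
\bar U(z):=e^{-q}+\sum_y\big(U(q;y)+\tilde U(q;y)\big)
\]
and $y$ runs over a $q$-net of the shell. Here we used that $e^{-t}$ times the probability of an event that occurs by time $t$ is at most the probability that it occurs before $\fe$.

The variable $\bar U(z)$ depends on the field outside $B(z,7q-1)$, while $F(z,\cdot)$ depends on the field in $B(z,q)$. They are therefore independent. By Lemma \ref{conf},
\[
\|\bar U(z)\|_{L^p}\le C((1+|z|)G(\phi'))^{1/2}e^{-q^{3a}/p}.
\]
Integration over $z$ and $z''$ completes the proof.
\end{proof}

Put $D:=(\log L)^{2/a}$. Then $D^C=L^{o(1)}$ and $e^{-cD^a}=O(L^{-\infty})$, by which we mean smaller than every power of $L$.

\begin{corollary}\label{reduce}
Let $\|F\|'_p\le1$. Then $\|\CL F\|_p\le L^C$ and $\|\CL(F-F^D)\|_p=O(L^{-\infty})$. If $\Phi$ is $\CD F$ or $\CL F-\CD F$, then
\[
\|\Phi\|_p\le L^{o(1)}[\Phi]_{p,1}+O(L^{-\infty}).
\]
\end{corollary}

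\begin{proof}
For $R=2^kD$, Lemma \ref{tail} gives
\[
\|\CL(F^{2R}-F^R)\|_p\le C(LR)^C\exp\big((200(1+2R/L))^a-R^a/20\big).
\]
The sum over $k\ge0$ is $O(L^{-\infty})$. So we may replace $F$ by $F^D$, and the first bound follows from Lemma \ref{tail}. In the definition of $\|\Phi\|_p$, use the approximation $0$ if $R^a\le(\log L)^{2/3}$, and use Lemma \ref{tail} otherwise.
\end{proof}

We now identify the direction that is not contracted. For a kernel $F$ put $v_F(z):=\int(x'-x)F(z,z')dz'$. If $F$ is balanced, we define $\kappa(F)$ as the response to a constant force $h\in\BR^d$:
\[
\BE\,v_F(0;b+h)=\kappa(F)h+o(|h|).
\]

\begin{lemma}\label{kappa}
(i) If $F$ is balanced and $\|F\|_p'<\infty$, then $\kappa(F)$ is a well-defined scalar, $|\kappa(F)|\le C\|F\|'_p$, and $\kappa(\CD F)=\kappa(F)$. For $R\ge1$,
\begin{equation}\label{kformula}
\big|\kappa(F)h-\BE[v_F(0;b)I_R(h)]\big|\le CR^Ce^{-R^a/20}|h|\,\|F\|'_p .
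\end{equation}
(ii) We have $\kappa(T^1_\ep)=1$ and $\kappa(T^2_\ep)=\kappa(T^4_\ep)=0$. The function $A(\ep):=-2\kappa(T^3_\ep)$ is continuous, and
\begin{equation}\label{A}
A(\ep)=2\beta\log(1/\ep)+A_0+o(1)\qquad(\ep\to0),
\end{equation}
where $A_0$ depends on the mollifier.
\end{lemma}

\begin{proof}
(i) For an $R$-local kernel, (\ref{CM}) shows that $\BE v_F(0;b+h)$ is smooth in $h$. Its derivative at $0$ is $\BE[v_F(0;b)I_R(\cdot)]$, and its first two derivatives are at most $CR^C[F]_{p,6}$ for $|h|\le1$. Summing over the pieces $F^{2R}-F^R$ gives differentiability, the bound and (\ref{kformula}). By isotropy, the mean vanishes at $h=0$ and the derivative is scalar.

Since $F$ is balanced and $K^0$ is symmetric in space, $v_{\CD F}(0)$ is $L^\gamma$ times an average of $v_F$ against a deterministic probability measure. Also, $\Theta_{1/L}(b+h)$ has the law of $b+L^{-\gamma}h$. Hence $\kappa(\CD F)=\kappa(F)$.

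(ii) We have $v_{T^k_\ep}=\Gamma V^0(b_\ep\cdot\nabla V^0)^{k-1}b_\ep$. The case $k=1$ is clear, and even $k$ are handled by the symmetry $b\mapsto-b$. For $k=3$, replacing the last factor by $h$ gives zero. Replacing the first factor gives the mean of a gradient, which is also zero. Only the middle factor contributes. Let $\hat\Sigma(\omega,k)$ be the spectral density of $w$. By (\ref{cov}) and scaling,
\[
-\kappa(T^3_\ep)=\int_0^\infty J(r,\ep/r)\frac{dr}r,\qquad J(r,y):=\frac1d\int\frac{k\cdot\hat\Sigma(\omega,k)k\;|\hat\varrho(y\circ(\omega,k))|^2}{(r^\alpha W(k/r)-i\omega)^2}\,d\omega\,dk .
\]
We have $\max(r^\alpha,\psi)\le r^\alpha W(\cdot/r)\le r^\alpha+\psi$. The function $|k|^{2-2\alpha}$ is locally integrable, with room to spare, since $2\gamma<d$. Hence, for some $s>0$,
\begin{gather*}
|J(r,y)|\le C(1+r)^{-s}(1+y)^{-s},\\
|J(r,y)-J(0,y)|\le Cr^s,\qquad|J(r,y)-J(r,0)|\le Cy^s .
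\end{gather*}
Moreover, $J(0,0)=\beta$ by (\ref{beta}), since $\int_0^\infty te^{-t(\psi-i\omega)}dt=(\psi-i\omega)^{-2}$. Splitting the integral at $r=\sqrt\ep$ gives (\ref{A}).
\end{proof}

The next two propositions are the main estimates of the paper.

\begin{proposition}\label{linear}
There is $\sigma>0$ such that, for large $L$, every balanced $F$ with $\kappa(F)=0$ satisfies $\|\CD F\|_p\le L^{-\sigma}\|F\|'_p$.
\end{proposition}

\begin{proof}
Let $\|F\|'_p=1$. By Corollary \ref{reduce}, it suffices to bound $[\CD F]_{p,1}$ by a negative power of $L$. Fix $\phi'$ and work in the old field $b_{(0,L]}+\Theta_{1/L}\phi'$. All estimates below are in $L^p$. By (\ref{reg}), those at a point $L\circ z$ carry a factor $C((1+|z|)G(\phi'))^{CL^{-\gamma}}$. After integration against $e^{-c|z|}$ this factor is at most $CG(\phi')$, and we omit it.

``\textit{Step 1}'': The density of $H^0=K^0$ is $L^{-d}g(L^{-1}\circ z)$. For $t>0$, the function $g(t,\cdot)$ is the convolution of $\Gamma$, the kernel of $e^{-tW}$, and a subprobability mixture of Gaussians with variance at most $3$. So $g$ and its derivatives are bounded by $Ce^{-c|z|}$ for $t>0$, uniformly in $L$. The same holds for the spatial derivatives at $t=0$.

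In (\ref{defL}), expand $K^0$ in $x''$ around $x$. The constant term vanishes because $F$ is balanced. By (\ref{decay}), the quadratic remainder contributes $O(L^{\alpha-2})$. In the linear term, the atoms of $\nu$ contribute $O(L^{-1})$. Replacing the time of $z''$ by that of $z$ in $K^0$ also costs $O(L^{-1})$; the jump of $g$ at time zero is met only when $L^\alpha t'$ lies between these two times. We obtain
\[
\CD F(0,z')=L^\gamma\int\varphi(z)\cdot v(L\circ z)\,dz+O(L^{\alpha-2}),\qquad|\varphi(z)|\le Ce^{-c|z|},
\]
where $\varphi$ is deterministic. Here $v:=v_{F^D}$, which differs from $v_F$ by $O(L^{-\infty})$.

``\textit{Step 2}'': Put $\ell:=L^{1/2+s}$ with $s>0$ small, and condition on $\chi:=b_{(\ell,L]}+\Theta_{1/L}\phi'$. Divide space-time into cells of size $\ell^\alpha\times\ell^d$. The contributions of the cells are then finitely dependent. By (\ref{MZ}), replacing $v$ by its conditional mean costs
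\[
CL^\gamma(\ell/L)^{(d+\alpha)/2}.
\]
We have $\gamma<(d+\alpha)/4$, because $3\alpha<d+4$. So this is a negative power of $L$ when $s$ is small.

``\textit{Step 3}'': The conditional mean of $v(y)$ is $f_\ell(\tau_y\chi)$, where $f_\ell(\phi):=\BE v(0;b_{(0,\ell]}+\phi)$. Let $\Lambda_\ell h:=\BE[v(0;b_{(0,\ell]})I_D(h)]$. We claim that
\begin{equation}\label{taylor}
|f_\ell(\phi)-f_\ell(0)-\Lambda_\ell\phi(0)|\le D^Ce^{C\sz\phi_{2D}}\big(\sz\phi_{2D}^2+\sz{\phi-\phi(0)}_{2D}\big),
\end{equation}
and that this also holds for $\ell=\infty$. If $\|I_D(\phi)\|_{L^2}\le1$, expand the exponential in (\ref{CM}). Otherwise $\sz\phi_{2D}\ge D^{-C}$. Each term on the left is then at most $D^Ce^{C\sz\phi_{2D}}$, as we see by cutting off $\phi$ outside $B_D$.

By isotropy of $F$, both $f_\ell(0)$ and $f_\infty(0)$ are $O(L^{-\infty})$. By (\ref{kformula}) and $\kappa(F)=0$, so is $\Lambda_\infty$. Thus $f_\infty(h)=O(D^C\ell^{-2\gamma})$ for $|h|=\ell^{-\gamma}$. On the other hand, averaging (\ref{taylor}) over $\phi=b_{(\ell,\infty)}+h$ gives $f_\infty(h)=\Lambda_\ell h+O(D^C\ell^{-2\gamma})$. Hence $\Lambda_\ell=O(D^C\ell^{-\gamma})$.

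Finally, apply (\ref{taylor}) to $\tau_y\chi$. This field has size $D^C\ell^{-\gamma}$ on $B_{2D}$, and its oscillation there has size $D^C\ell^{-1-\gamma}$. It follows that $L^\gamma f_\ell(\tau_y\chi)=O(D^CL^\gamma\ell^{-2\gamma})=O(D^CL^{-2\gamma s})$.
\end{proof}

\begin{proposition}\label{lip}
There is $\sigma>0$ such that the following holds for large $L$, after decreasing $\eta_L$. Suppose that $(\ep/L,\la)$ and $(\tilde\ep/L,\tilde\la)$ are confined, and that $\delta=\delta^{\ep,\la}$ and $\tilde\delta=\delta^{\tilde\ep,\tilde\la}$ have $\|\cdot\|_{p_0}$ at most $\eta_L$. Then
\[
\|\CL F-\CD F\|_p\le L^{-\sigma}\|F\|_p' .
\]
\end{proposition}

\begin{proof}
By Corollary \ref{reduce} and Lemma \ref{tail}, we may assume that $F$ is $D$-local with $[F]_{p,6}\le C$, restrict (\ref{defL}) to $z\in L\circ B_D$, and estimate only $[\cdot]_{p,1}$. We work in the old field $\xi+\phi$, with $\phi=b_{(1,L]}+\Theta_{1/L}\phi'$, and first condition on $\phi$. Fix the times $t$ and $t''$ of $z$ and $z''$. The set of relevant pairs has $\nu\otimes\nu$-measure at most $CL^\alpha D^2$.

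``\textit{Step 1}'': We bound the difference of the propagators by a sum of local terms. Let $T_D(z_1,\cdot)$ be the part of $T(z_1,\cdot)$ that comes from paths which, with both Gaussian displacements, stay in $B(z_1,D-1)$. Put
\[
\bar\delta(z_1;t_2):=2\int|T_D-T^0|(z_1,(t_2,x_2))\,dx_2 .
\]
This depends only on the field in $B(z_1,D)$, and it is at most $4e^{-(t_2-t_1)}$. Since $T\ge T_D$, and $T$ and $T^0$ have the same mass on each slice, $\bar\delta$ dominates the integral of $|\delta|$ over the slice. By Lemma \ref{conf} and (\ref{decay}),
\[
\BE\bar\delta(z_1;t_2)\le CG(\tau_{z_1}\phi)\eta,\qquad \eta:=\eta_L+e^{-D^a}.
\]
Now $H-H^0=H^0\delta M$ and $\tilde K-K^0=M^0\tilde\delta\tilde K$. By (\ref{dens}),
\[
|H-H^0|(0,z)\le\int H^0(0,z_1)\int\bar\delta(z_1;t-s_1)\,\nu(ds_1)\,\nu(dt_1)dx_1 .
\]
The same type of bound holds for $|\tilde K-K^0|$, with $CL^{-d}M^0(z'',z_1)$ in place of $H^0(0,z_1)$. The free kernels have exponential tails in the new units. So points $z_1\notin L\circ B_{D^2}$ contribute $O(L^{-\infty})$.

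Cover $L\circ B_{D^2}$ by lattice cubes $Q\subset\BR^{1+d}$ of side $D$. Let $e_Q$ be the sum of the parts of the two integrals with $z_1\in Q$, without the factors $H^0$ and $CL^{-d}M^0$. Using (\ref{dens}) again, we get, uniformly in $x$ and $x''$,
\begin{equation}\label{HK}
|H\tilde K-H^0K^0|\le CL^{-2d}\sum_Qe_Q+O(L^{-\infty}).
\end{equation}
The variable $e_Q$ depends only on the field within distance $D$ of $Q$. With $G_Q:=\sup_{y\in Q}G(\tau_y\phi)$, it satisfies
\[
0\le e_Q\le D^C,\qquad\BE e_Q\le D^CG_Q\eta .
\]

``\textit{Step 2}'': Let $F_Q$ be the integral of $|F(z,z'')|$ over $x''$ and over those $x$ for which $z=(t,x)\in Q\cap(L\circ B_D)$. This variable is also local, and $\|F_Q\|_{L^p}\le D^CG_Q^6$. At most $CL^d$ of the $F_Q$ are non-zero. We must estimate $\sum_{Q,Q'}e_QF_{Q'}$.

If $Q$ and $Q'$ are more than $3D$ apart, the two factors are independent, and $\|e_QF_{Q'}\|_{L^p}\le D^CG_QG_{Q'}^6\eta^{1/p}$. The remaining products form a finitely dependent family, to which we apply (\ref{Ros}). Each has $L^p$ norm at most $D^CG_{Q'}^6$. By H\"older's inequality, each has mean at most $D^CG_QG_{Q'}^6\eta^{1/2}$. Integrating over $b_{(1,L]}$ by (\ref{reg}), we obtain
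\[
\Big\|\sum_{Q,Q'}e_QF_{Q'}\Big\|_{L^p}\le G(\phi')\big(D^CL^{d/p}+L^C\eta^{1/p}\big).
\]
Insert this and (\ref{HK}) into (\ref{defL}), and integrate over the two times. The result is
\[
[\CL F-\CD F]_{p,1}\le D^CL^{\alpha-d+d/p}+L^C\eta^{1/p}+O(L^{-\infty}).
\]
Since $p\ge p_0$, we have $\alpha-d+d/p\le(\alpha-d)/2<0$. The assertion follows for small $\eta_L$.
\end{proof}

\section{The Flow of the Effective Coupling}

In this section $\beta\ne0$. The \emph{effective coupling} of a model is
\[
\mu(\ep,\la):=\kappa(\delta^{\ep,\la}).
\]
It is continuous in $(\ep,\la)$. Indeed, $T^{\ep,\la}$ is continuous for each realization of $b$, so Lemma \ref{init} and (\ref{kformula}) show that $\mu$ is a locally uniform limit of continuous functions. We say that a balanced kernel is \emph{in the cone} (for the exponent $p$) if $\|F\|_p\le2C_0|\kappa(F)|$.

\begin{lemma}\label{cone}
Let $L$ be large, let $\CL$ be as in Proposition \ref{lip}, and let $F$ be balanced with $\|F\|_p<\infty$.\\
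(i) If $F$ is in the cone, then so is $\CL F$, and $|\kappa(\CL F)-\kappa(F)|\le\frac14|\kappa(F)|$.\\
(ii) If $\CL F$ is not in the cone, then $\|\CL F\|_p\le\frac12\|F\|_p$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{linear} to $F-\kappa(F)T^1_1$. Together with Lemmas \ref{init} and \ref{kappa} and Proposition \ref{lip}, this gives
\[
|\kappa(\CL F)-\kappa(F)|\le CL^{-\sigma}\|F\|_p,\qquad\|\CL F\|_p\le C_0|\kappa(\CL F)|+CL^{-\sigma}\|F\|_p .
\]
Both statements follow.
\end{proof}

We now fix $L$ so large that all the preceding results hold and $L^{-\sigma}\le1/100$. From now on, constants may depend on $L$. Let $\bar\mu>0$ be small. A model $(\ep,\la)$ is \emph{admissible} if $\la\le\bar\mu$ and $|\mu(\ep',\la)|\le\bar\mu$ for all $\ep'\in[\ep,1]$.

\begin{lemma}\label{adm}
If $(\ep,\la)$ is admissible, then $(\ep/L,\la)$ is confined, and
\begin{gather*}
\|\delta^{\ep',\la}\|_p\le2C_0\,\mu(\ep',\la)\quad\text{for }\ep'\in[\ep/L,1],\\
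\tfrac34\mu(\ep,\la)\le\mu(\ep/L,\la)\le\tfrac54\mu(\ep,\la).
\end{gather*}
\end{lemma}

\begin{proof}
For $\ep'\in[1/L,1]$, Lemma \ref{init} gives $\delta^{\ep',\la}=\la T^1_{\ep'}+O(\la^2)$. So this kernel is in the cone, and $\mu=\la+O(\la^2)$. Condition (\ref{C}) holds in this range, since the drift is at most $1$ on $B_{3R_0}$ with probability $1-O(\la)$.

Suppose that (\ref{C}) and the cone property hold on $[\ep'',1]$, where $\ep''\ge\ep$. On this interval $\|\delta\|_p\le2C_0\bar\mu\le\eta_L$. Lemma \ref{prop} extends (\ref{C}) to $[\ep''/L,1]$. Then (\ref{exact}), with one free model, and Lemma \ref{cone}(i) extend the other assertions. We conclude by induction.
\end{proof}

\begin{proposition}\label{flow}
There is $\beta'\in\BR$, independent of the mollifier, with the following property. Put
\[
\Psi(\mu):=\mu^{-2}+2\beta'\log\mu,\qquad\vartheta(\ep,\la):=\Psi(\la)+A(\ep).
\]
If $\la>0$ and $(\min(L\ep,1),\la)$ is admissible, then
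\[
|\Psi(\mu(\ep,\la))-\vartheta(\ep,\la)|\le C\max(\la,\mu(\ep,\la)).
\]
\end{proposition}

\begin{proof}
Put $F\star F':=FM^0F'$. For $k\le6$,
\begin{equation}\label{prod}
\|F_1\star\dots\star F_k\|'_p\le C\prod_i\|F_i\|_{6p}.
\end{equation}
To see this, approximate each of the at most eleven factors within distance $R/11$. Then use H\"older's inequality, the analogue of (\ref{decay}) for $\|\cdot\|_{6p}$, and the exponential tails of $M^0$. Iterating $K=K^0+M^0\delta K$ in (\ref{exact}), with the free model on the left, we get
\begin{equation}\label{expand}
\delta^{\ep/L,\la}=\sum_{l=1}^5\CD(\delta^{\star l})+\CL(\delta^{\star6}),\qquad\delta=\delta^{\ep,\la}.
\end{equation}
For an admissible model, the last term is $O(\mu^6)$ by Lemma \ref{adm}, (\ref{prod}) and Corollary \ref{reduce}.

``\textit{Step 1}'': Fix $\ep$ and let $\la\to0$. By Lemmas \ref{init} and \ref{kappa}, we may use $\mu=\mu(\ep,\la)$ as the expansion variable:
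\begin{gather*}
\delta^{\ep,\la}=P_\ep(\mu)+O_\ep(\mu^6),\qquad P_\ep(\mu)=\sum_{k=1}^5\mu^kP^k_\ep,\\
\mu^{-2}=\la^{-2}+A(\ep)+B(\ep)\la^2+O_\ep(\la^3).
\end{gather*}
The last line defines $B(\ep)$. We have $\kappa(P^1_\ep)=1$ and $\kappa(P^k_\ep)=0$ for $k\ge2$.

Let $N^k_\ep$ be the coefficient of $\mu^k$ in $\sum_{l=2}^5\CD(P_\ep(\mu)^{\star l})$. It is a polynomial in $P^1_\ep,\dots,P_\ep^{k-1}$. Put $f_\ep(\mu):=\mu+\sum_{k=2}^5\kappa(N^k_\ep)\mu^k$. Comparing coefficients in (\ref{expand}) gives $\mu(\ep/L,\la)=f_\ep(\mu)+O_\ep(\mu^6)$ and
\begin{equation}\label{formal}
P_{\ep/L}(f_\ep(\mu))=\CD P_\ep(\mu)+\sum_{k=2}^5\mu^kN^k_\ep\pmod{\mu^6}.
\end{equation}
Thus $P^k_{\ep/L}-\CD P^k_\ep$ is a polynomial in the coefficients of order less than $k$. By Proposition \ref{linear}, $\CD$ contracts the kernel of $\kappa$ by the factor $1/100$. We argue by induction on $k$, using (\ref{prod}) and starting from $\ep\in(1/L,1]$. For $p\le6^{11-k}p_0$, we obtain
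\[
\|P^k_\ep\|_p\le C,\qquad\|P^k_\ep-P^k_{\tilde\ep}\|_p\le C2^{-n}\quad\text{if }\ep,\tilde\ep\le L^{-n}.
\]
The second bound holds also when the two mollifiers are different.

The coefficients of $f_\ep$ are therefore bounded and converge at the same rate. By the expansion of $\mu^{-2}$ for the cutoffs $\ep$ and $\ep/L$,
\[
f_\ep(\mu)^{-2}=\mu^{-2}+\Delta A+\Delta B\,\mu^2+O(\mu^3),
\]
where $\Delta A:=A(\ep/L)-A(\ep)$ and $\Delta B:=B(\ep/L)-B(\ep)$ are polynomials in these coefficients. By (\ref{A}), the limit of $\Delta A$ is $2\beta\log L$. Define $\beta'$ so that the limit of $\Delta B$ is $2\beta\beta'\log L$. Then $\beta'=\lim_{\ep\to0}B(\ep)/(2\beta\log(1/\ep))$, so it depends neither on $L$ nor on the mollifier.

``\textit{Step 2}'': Let $\ep_n:=\ep_0L^{-n}$ with $\ep_0\in(1/L,1]$. Put $\mu_n:=\mu(\ep_n,\la)$ and $E_n:=\delta^{\ep_n,\la}-P_{\ep_n}(\mu_n)$, so that $\kappa(E_n)=0$. We consider those $n$ for which $n=0$ or $(\ep_{n-1},\la)$ is admissible. We claim that
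\[
\|E_n\|_p\le C\mu_n^k\qquad\text{for }1\le k\le6,\ p\le6^{7-k}p_0 .
\]
The case $k=1$ follows from Lemma \ref{adm}, and the case $n=0$ from Lemma \ref{init}. Assume the claim for some $k\le5$. By (\ref{prod}), (\ref{expand}) and (\ref{formal}),
\[
\delta^{\ep_{n+1},\la}=\CD E_n+P_{\ep_{n+1}}(f_{\ep_n}(\mu_n))+O(\mu_n^{k+1})
\]
for $p\le6^{6-k}p_0$. Applying $\kappa$, we get $\mu_{n+1}=f_{\ep_n}(\mu_n)+O(\mu_n^{k+1})$. Hence $\|E_{n+1}\|_p\le\frac1{100}\|E_n\|_p+C\mu_n^{k+1}$. Since $\mu_{n+1}\ge\frac34\mu_n$, the claim follows for $k+1$. In particular,
\begin{equation}\label{step}
\mu_{n+1}^{-2}=\mu_n^{-2}+\Delta A+\Delta B\,\mu_n^2+O(\mu_n^3).
\end{equation}

``\textit{Step 3}'': By (\ref{step}) and the choice of $\beta'$,
\[
\Psi(\mu_{n+1})-\Psi(\mu_n)=A(\ep_{n+1})-A(\ep_n)+O(2^{-n}\mu_n^2+\mu_n^3).
\]
Also $\Psi(\mu_0)=\vartheta(\ep_0,\la)+O(\la^2)$. Summing (\ref{step}) gives
\[
\mu_n^{-2}-\mu_m^{-2}=2\beta(n-m)\log L+O\big(1+\bar\mu^2(n-m)\big),\qquad m\le n .
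\]
Take $\bar\mu$ small. Since $\beta\neq0$, we get $\mu_m\le2\max(\mu_0,\mu_n)$, and every unit interval contains at most $C$ of the numbers $\mu_m^{-2}$. Therefore $\sum_{m<n}\mu_m^3\le C\max(\mu_0,\mu_n)$. Summing the increments of $\Psi$ completes the proof.
\end{proof}

We take $\bar\mu$ so small that $\Psi$ is decreasing on $(0,2\bar\mu]$.

\begin{corollary}\label{crit}
There is $\theta_0$ such that $(\ep,\la)$ is admissible whenever $0<\la\le\bar\mu/2$ and $\vartheta(\ep',\la)\ge\theta_0$ for all $\ep'\in[\ep,1]$.
\end{corollary}

\begin{proof}
The model $(\ep',\la)$ is admissible for $\ep'\in[1/L,1]$, by Lemma \ref{init}. Suppose that $(L\ep',\la)$ is admissible and $\ep'\ge\ep$. Then $\mu(\ep',\la)\le2\bar\mu$ by Lemma \ref{adm}, and $\Psi(\mu(\ep',\la))\ge\theta_0-C$ by Proposition \ref{flow}. For large $\theta_0$ this forces $\mu(\ep',\la)\le\bar\mu$. We conclude by induction.
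\end{proof}

\section{Existence and Uniqueness of the Limit}

All our families of laws are covariant under translations, so it suffices to consider the starting point $z=0$. In a sequence of models, the mollifier may alternate between the two that we fixed.

\begin{proposition}\label{conv}
Let $(\ep_i,\la_i)$ be admissible models with $\ep_i\to0$ and $\mu(\ep_i,\la_i)\to m$.\\
(i) For every $k\ge0$, the sequence $\delta^{L^k\ep_i,\la_i}$ is Cauchy for $\|\cdot\|_{p_0}$.\\
(ii) The laws $\bfP^{\ep_i,\la_i}_0$ converge to a random law $\bfQ^m$ that depends only on $m$. Under $\bfQ^m$, the path is the sum of a copy of $S$ and a continuous process.\\
(iii) We have $\bfQ^0=\bfP_0^\infty$. If $m>0$, then $\bfQ^m$ is not almost surely constant.
\end{proposition}

\begin{proof}
(i) Let $\ep_i,\ep_{i'}\le L^{-n}$ and $F_k:=T^{L^k\ep_i,\la_i}-T^{L^k\ep_{i'},\la_{i'}}$ for $k\le n$. By (\ref{exact}) and Lemma \ref{adm}, $F_{k-1}=\CL F_k$ with an operator $\CL$ to which Lemma \ref{cone} applies. If $F_k$ is in the cone, then $|\kappa(F_k)|\le(4/3)^k|\kappa(F_0)|$. If it is not, then none of $F_k,\dots,F_n$ is in the cone, and $\|F_k\|_{p_0}\le2^{k-n}\|F_n\|_{p_0}$. In both cases
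\[
\|F_k\|_{p_0}\le2C_0(4/3)^k|\mu(\ep_i,\la_i)-\mu(\ep_{i'},\la_{i'})|+C2^{k-n}.
\]

(ii) We show that the laws are Cauchy in probability, for the bounded Lipschitz distance. Fix a time horizon $t_0$. For $\ep_i\le r\le1$, let $U_r$ be the function $U$ of the model $(\ep_i/r,\la_i)$ in the field $\Theta_rb$. By Lemma \ref{conf}, $\BE U_r(R;z)\le Ce^{-R^{3a}}$. The estimates below are uniform in $i$, provided that $\ep_i$ is smaller than the scales involved.

``\textit{Step 1}'': The number and the sizes of the jumps with marks above $1$ before $t_0$ are tight. Apply the bound on $U_1$ with radii $R,4R,16R,\dots$ to the pieces between these jumps. It follows that $\sup_{t\le t_0}|X_t|$ is tight under the averaged law, for starting points in $B_1$.

Next, $r^{-1}\circ B_R$ is covered by $C_Rr^{-C}$ balls of radius $r^{-1/2}$, and the mean number of marks above $r$ is $t_0r^{-\alpha}$. So, with averaged probability tending to $1$ as $r\to0$, the path moves by at most $4\sqrt r$ between consecutive marks above $r$.

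``\textit{Step 2}'': Let $r=L^{-k}$, and start $X$ from the law $N(0,r^2\mathrm{Id})$. Split each jump with mark above $r$ into three parts as in Section 3, and let $Y_0=0,Y_1,Y_2,\dots$ be the resulting chain. By Step 1, the step function through the $Y_n$ is within $5\sqrt r$ of $X$ on $[0,t_0]$, with averaged probability tending to $1$ as $r\to0$.

After rescaling, the chain has kernel $T^{L^k\ep_i,\la_i}j_\infty$, where $j_\infty$ is $j$ with $L=\infty$. By (i) and stationarity, these kernels are Cauchy in mean total variation, uniformly in the starting point. Each $Y_n$, $n\ge1$, has a density bounded by a constant depending on $r$, and is tight under the averaged law. By induction on $n$, the law of $(Y_1,\dots,Y_n)$ is Cauchy in mean total variation.

``\textit{Step 3}'': It remains to show that the mean distance between the laws started from $(0,x)$ and from $0$ tends to zero as $x\to0$, uniformly for large $i$. Choose scales $|x|\ll r_1\ll\dots\ll r_n\ll1$. Run the two solutions with the same times and marks. Put $s_0:=0$, and let $s_l$ be the first time after $s_{l-1}$ with a mark above $r_l$. At $s_l$, couple the two Gaussian jumps so as to maximize the probability that the solutions meet. At all other times use the same jumps. Once the solutions have met, they stay together.

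Suppose that both positions at time $s_{l-1}$ lie in $r_l\circ B_R$ and that $U_{r_l}(R;0)\le1/4$. With conditional probability at least $1/2$, both stay in $r_l\circ B_{3R}$ before $s_l$. So they meet at $s_l$ with conditional probability at least $c_R>0$. By Markov's inequality, at least half of the indices $l$ satisfy $U_{r_l}(R;0)\le1/4$, outside an event of probability $Ce^{-R^{3a}}$. The condition on the positions holds for all $l$ with averaged probability close to $1$ if the ratios of the scales are large; this follows from the bound on $U_{r_{l-1}}$. For the same reason, both paths stay close to $0$ up to $s_n$. The averaged probability of not meeting is thus at most $Ce^{-R^{3a}}+(1-c_R)^{n/2}+o(1)$. We choose $R$, then $n$, then the scales.

Steps 2 and 3 prove convergence. Interlacing two sequences shows that the limit depends only on $m$. Under each $\bfP_0^{\ep_i,\la_i}$, the jumps of $X$ form the Poisson process of jumps of $S$, and this passes to the limit. Subtracting the compensated sum of the jumps leaves a continuous process.

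(iii) For $m=0$, interlace with free models. Now suppose that $\bfQ^m$ is almost surely constant. Then so are the limits from all other starting points. Let $\pi(y)$ be the conditional probability that a jump of size $y$ has a mark above $1$. For $f\in C_b(\BR^{1+d})$ and $z=(s,x)$,
\[
Vf(z)=\int_0^\infty\bfE^{\ep,\la}_z\Big[f(s+t,X_t)\prod_{t'\le t}\big(1-\pi(X_{t'}-X_{t'-})\big)\Big]dt .
\]
The integrand is at most $e^{-t}\sup|f|$. Jumps shorter than $\eta$ change the product by at most $Ct\eta^d$ in mean. The product over the other jumps is almost surely continuous in the Skorokhod topology. Hence the limit of $T^{\ep_i,\la_i}$ is deterministic. By (i), $v_{\delta^{\ep_i,\la_i}}(0)$ then converges in $L^2$ to a constant. Since $I_R(h)$ is centered, (\ref{kformula}) gives $m\le CR^Ce^{-R^a/20}$ for every $R$. So $m=0$.
\end{proof}

\subsection*{Proof of Theorem \ref{trivial}}
Since $\beta>0$, the function $A$ is bounded below and tends to $+\infty$. By Corollary \ref{crit}, there is $\la_0>0$ such that all models with $\la\le\la_0$ are admissible. Proposition \ref{flow} gives $\mu(\ep,\la)\to0$ as $\ep\to0$, uniformly in $\la\le\la_0$. In fact, $\mu(\ep,\la)\sim(2\beta\log(1/\ep))^{-1/2}$ for fixed $\la\in(0,\la_0]$. The theorem follows from Proposition \ref{conv}. \qed

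\subsection*{Proof of Theorem \ref{main}}
Put $\theta_\varrho:=\beta'\log(2|\beta|)-A_0$. By (\ref{A}), condition (\ref{window}) implies that $\la_\ep\to0$ and $\vartheta(\ep,\la_\ep)\to\theta$.

``\textit{Existence}'': Consider models with $\ep_i\to0$, $\la_i\to0$ and $\vartheta(\ep_i,\la_i)\to\theta$. Since $\beta<0$, we have $A(\ep')\ge A(\ep)-C$ for $\ep'\ge\ep$. By Corollary \ref{crit}, there is $\theta_1$ such that these models are admissible for large $i$ if $\theta\ge\theta_1$. Assume this for now. By Proposition \ref{flow},
\[
\Psi(\mu(\ep_i,\la_i))=\vartheta(\ep_i,\la_i)+O(1).
\]
If $\theta=\infty$, then $\mu(\ep_i,\la_i)\to0$, and the laws converge to $\bfP^\infty$ by Proposition \ref{conv}. If $\theta<\infty$, then every subsequence has a further subsequence along which $\mu(\ep_i,\la_i)\to m>0$. Along it, the laws converge to $\bfQ^m$.

``\textit{Uniqueness}'': We first show that $\vartheta(\ep_i,\la_i)$ converges along every sequence of admissible models with $\ep_i\to0$, $\la_i\to0$ and $\mu(\ep_i,\la_i)\to m>0$. By Proposition \ref{flow}, the sequence $\vartheta(\ep_i,\la_i)$ is bounded. By Proposition \ref{conv}(i) and Lemma \ref{adm}, $\mu(L^k\ep_i,\la_i)$ has a limit $m_k>0$. Apply Proposition \ref{flow} with the cutoff $L^k\ep_i$ and use (\ref{A}). This gives
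\[
\limsup_{i\to\infty}\big|\vartheta(\ep_i,\la_i)+2|\beta|k\log L-\Psi(m_k)\big|\le Cm_k .
\]
It follows that $m_k\to0$, and then that $\vartheta(\ep_i,\la_i)$ converges.

Now take two sequences with the same finite $\theta\ge\theta_1$, whose effective couplings tend to $m_1<m_2$. Let $(\ep_i,\la_i)$ be the second one. Since $\mu$ is continuous and $\mu(1,\la_i)\to0$, there are $r_i\in[\ep_i,1]$ with $\mu(\ep_i/r_i,\la_i)=m_1$. By Proposition \ref{flow} and (\ref{A}), the $r_i$ are bounded away from zero, so we may assume that $r_i\to r>0$. Interlace the models $(\ep_i/r_i,\la_i)$ with the first sequence. By the previous paragraph, $\theta+2|\beta|\log(1/r)=\theta$, so $r=1$. The maps $\Theta_r$ preserve the law of $b$ and depend continuously on $r$, so they act continuously in probability on measurable functions of $b$. Hence, by (\ref{zoom}),
\[
\bfQ^{m_1}=\lim_{i\to\infty}\big(\CZ_{r_i}\bfP^{\ep_i,\la_i}\big)_0=\bfQ^{m_2}.
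\]
So the limit depends only on $\theta$, and we call it $\bfP^\theta$. It is the same for the two mollifiers, which were arbitrary.

``\textit{Scaling}'': By (\ref{A}), $\vartheta(\ep/r,\la)=\vartheta(\ep,\la)+2|\beta|\log(1/r)+o(1)$. Given any $\theta\in\BR$, choose $r$ so small that $\theta+2|\beta|\log(1/r)\ge\theta_1$. Since $\bfP^{\ep,\la}=\CZ_{1/r}\bfP^{\ep/r,\la}$, assertion (i) holds for every $\theta$. The same identity gives the scaling relation in (iii). Assertion (ii) follows from Proposition \ref{conv} and scaling.

The case $\theta=\infty$ of (i) and a diagonal argument show that $\bfP^\theta_z\to\bfP^\infty_z$ as $\theta\to\infty$. Finally, suppose that $\bfP^\theta=\bfP^{\theta'}$ with $\theta<\theta'$. By the scaling relation, $\bfP^\theta=\bfP^{\theta+n(\theta'-\theta)}$ for all $n$. Letting $n\to\infty$ gives $\bfP^\theta=\bfP^\infty$, which contradicts (ii). \qed

\end{document}
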